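\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{TheoremA}{Theorem}
\renewcommand{\theTheoremA}{\Alph{TheoremA}}
\newtheorem{CorollaryA}[TheoremA]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\Mb{\mathbb{M}}
\def\cS{\mathcal{S}}
\def\cM{\mathcal{M}}
\def\Emb{\operatorname{Emb}}
\def\Imm{\operatorname{Imm}}
\def\can{\mathrm{can}}

\begin{document}

\title{Infinitely many Lagrangian knots in $\R^{2n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that closed Lagrangian submanifolds of the standard symplectic vector space can be knotted for purely symplectic reasons. For every $n\geq 3$, there are infinitely many monotone Lagrangian embeddings of one closed manifold into $\C^n$ which are formally isotopic, but whose images are pairwise not Lagrangian isotopic. These examples are non-orientable. A second construction, modelled on the Oakley--Usher Lagrangians and their Chekanov counterparts studied by Brendel--Piccirilli, gives orientable ones: a knotted $S^1\times S^3$ in $\C^4$, and infinite families for all $n\geq 7$. The knots persist in Darboux balls of geometrically bounded, symplectically aspherical manifolds.
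\end{abstract}

\maketitle

\section{Introduction}

The problem of Lagrangian knots, posed by Arnold \cite{Arn}, asks when two Lagrangian submanifolds can be deformed into each other; see \cite{PS} for a survey. If the deformation has to be Hamiltonian, there are many knots even in $\C^n=\R^{2n}$. The first ones are due to Chekanov \cite{Che} and Eliashberg--Polterovich \cite{EP}. Auroux \cite{Aur} found infinitely many monotone tori in $\C^3$, and Brendel \cite{Bre} found exotic tori in arbitrarily small Darboux balls. Much less is known when all Lagrangian isotopies are allowed. Any two Lagrangian tori in $\C^2$ are Lagrangian isotopic \cite{DGI}. In higher dimensions, the examples of non-isotopic closed Lagrangians in $\C^n$ that we know of differ in a classical invariant: the smooth knot type, the Gauss map, or the pair of area and Maslov classes.

Brendel and Piccirilli \cite{BP} recently examined the possible meanings of knottedness for Lagrangians other than tori, by comparing the Lagrangians of Oakley--Usher \cite{OU} with Chekanov versions of them. There too, the obstructions to Lagrangian isotopy are topological. In this paper we construct Lagrangians in $\C^n$ for which all classical invariants agree and which are nevertheless not Lagrangian isotopic.

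\subsection{New Lagrangian knots}

Two Lagrangian embeddings $f_0,f_1\colon L\to\C^n$ are \emph{formally isotopic} if there are a smooth isotopy $f_t$ between them and a family of fibrewise injective bundle maps $\Psi_{t,s}\colon TL\to\C^n$, for $t,s\in[0,1]$, such that
\[
\Psi_{t,0}=df_t,\qquad \Psi_{0,s}=df_0,\qquad \Psi_{1,s}=df_1,
\]
and each $\Psi_{t,1}$ has Lagrangian image. Two Lagrangian submanifolds are formally isotopic if they have formally isotopic parametrizations. They are then smoothly isotopic and homotopic through Lagrangian immersions. If Lagrangian isotopy obeyed an $h$-principle, they would also be Lagrangian isotopic.

\begin{TheoremA}\label{thm:A}
For every $n\geq 3$, there are a closed connected $n$-manifold $L$ and infinitely many monotone Lagrangian embeddings $L\to\C^n$, with the same area class and the same Maslov class, such that
\begin{itemize}
\item any two of the embeddings are formally isotopic;
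\item no two of their images are Lagrangian isotopic.
\end{itemize}
\end{TheoremA}

This is an analogue of Auroux's theorem with Lagrangian isotopy in place of Hamiltonian isotopy. For $n=3$, the manifold $L$ is the union of a trefoil exterior and the product of a M\"obius band with a circle. In all dimensions $L$ is non-orientable and its minimal Maslov number is one. The second theorem shows that knotting does not depend on these features.

\begin{TheoremA}\label{thm:B}
There are closed orientable monotone Lagrangians in $\C^n$ of minimal Maslov number two which are formally isotopic, have the same area class, and are pairwise not Lagrangian isotopic. More precisely, there are
\begin{itemize}
\item two such copies of $S^1\times S^3$ for $n=4$;
\item two such copies of $S^1\times S^3\times S^{n-4}$ for every $n\geq 6$;
\item infinitely many such copies of a single manifold for every $n\geq 7$.
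\end{itemize}
\end{TheoremA}

The knots cannot be untied in an aspherical ambient space. This applies for instance to the spaces $T^*S^n$ and $T^*\R P^n$ considered in \cite{BP}.

\begin{CorollaryA}\label{cor:C}
Let $(X,\omega)$ be a geometrically bounded symplectic manifold of dimension at least six with $\omega|_{\pi_2(X)}=0$. Every Darboux ball in $X$ contains infinitely many closed Lagrangians which are formally isotopic in the ball and pairwise not Lagrangian isotopic in $X$.
\end{CorollaryA}

\subsection{Construction}

All our examples have first Betti number one. A Lagrangian isotopy can then only rescale the area class, so holomorphic discs of minimal area never bubble. The free homotopy classes of their boundaries give an invariant of Lagrangian isotopy. The task is to prescribe these discs while keeping both $b_1=1$ and the formal class.

For Theorem~\ref{thm:A}, we start from a Lagrangian M\"obius band in $\C^2$ which bounds a single disc of minimal area and degenerates to a cone. The product of this cone with a circle has a loose link, and so it can be capped off by a Lagrangian trefoil exterior. On the resulting Lagrangian in $\C^3$, the boundaries of the discs foliate a one-sided torus, with infinitely many choices for the slope. Collapsing them gives a Dehn filling of the trefoil exterior, which remembers the slope. We do not compute the formal class of each embedding. Instead, we show that only finitely many classes are available.

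For Theorem~\ref{thm:B}, we compare a twisted bundle of Clifford tori over an isotropic submanifold with the corresponding bundle of Chekanov tori. As in \cite{BP}, the two are lifts of circles in a reduced plane, and only the first circle encloses the singular point. For $S^1\times S^3$, the reduction is by $\operatorname{SU}(2)$. The usual Lagrangian isotopy between the two tori leaves the zero level of the moment map. In a twisted bundle, the curvature prevents this isotopy from being Lagrangian, but it remains totally real.

\subsection{Relation to earlier work}

Closed Lagrangians in $\C^n$ have been distinguished up to Lagrangian isotopy by Maslov numbers \cite{Pol1,Oga}, and by Gauss maps and smooth knot types \cite{Bor,DE}; see also \cite{Nem}. The closest precedent is an observation of Polterovich--Schlenk \cite{PS}: the standard $S^1\times S^4\subset\C^5$ is not Lagrangian isotopic to the one from \cite{EEMS}, because the ratios of area to Maslov class have opposite signs. Their argument also rests on $b_1=1$. To our knowledge, no pair of formally isotopic, non-isotopic closed Lagrangians in $\C^n$ with equal area classes was known. In other ambient spaces there are Seidel's knotted spheres \cite{Sei} and the recently announced counterexample to the nearby Lagrangian conjecture \cite{OAI}. These are closed exact Lagrangians, which do not exist in $\C^n$.

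Several ingredients come from elsewhere. Counting discs of minimal area goes back to \cite{EP}, and free homotopy classes of their boundaries are used in \cite{Dam}. Closed Lagrangians were built from the caps of Eliashberg--Murphy \cite{EMu} in \cite{EEMS}, and Yoshiyasu \cite{Yos} capped off spun Legendrian knots to obtain non-orientable Lagrangians in $\C^3$ of minimal Maslov number one. The cone and the M\"obius band belong to the families in \cite{SW,Mir}. The tubes of Section~\ref{ssec:tubes} are a version of a construction in \cite{ALP}. The deformation of the moment level is the one used in \cite{EP} and \cite[Section~4.1]{BP}.

\subsection{Outline of the paper}

Section~\ref{sec:prelim} proves a finiteness result for formal classes and defines the invariant. Section~\ref{sec:construction} contains the two constructions. In Section~\ref{sec:comparison} we deduce Theorems~\ref{thm:A} and~\ref{thm:B} and Corollary~\ref{cor:C}.

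\subsection*{Notation and conventions}

We write $S^1=\R/\Z$. On $\C^n$ we use $\omega=d\lambda_0$ with $\lambda_0=\frac12\sum(x_j\,dy_j-y_j\,dx_j)$, and on cotangent bundles $\omega_{\can}=d\lambda_{\can}$. The area and Maslov classes of a Lagrangian $L\subset\C^n$ are regarded as elements of $H^1(L;\R)$. It is monotone if the first is a positive multiple of the second. Almost complex structures are tame, and agree with a fixed geometrically bounded one outside a compact set. When $n=3$, the symbol $S^{n-3}$ stands for a point.

\section{Preliminaries}\label{sec:prelim}

\subsection{Framings and formal isotopies}\label{ssec:framings}

A \emph{framing} of a manifold $N$ is a homotopy class of stable trivializations of $TN\otimes\C$. If $\dim N=n$, this is the same as a homotopy class of Lagrangian monomorphisms $TN\to\C^n$, so a Lagrangian immersion induces a framing. By the Gromov--Lees $h$-principle \cite{Gro,Lee,EMi}, every framing of a closed $n$-manifold is induced by a Lagrangian immersion into $\C^n$, which is unique up to Lagrangian regular homotopy. The existence statement also holds relative to the boundary, provided that some primitive of $\omega$ on $\C^n$ pulls back to zero near the boundary.

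A framing has a Maslov class, which is an integral lift of $w_1(N)$. Two framings differ by a map to the stable unitary group $\mathrm U$. Since $\pi_1(\mathrm U)=\Z$ and $\pi_2(\mathrm U)=0$, we have the following facts.
\begin{itemize}
\item If $N$ has a framing, every integral lift of $w_1(N)$ is the Maslov class of a framing.
\item If $N$ is homotopy equivalent to a $2$-complex, the Maslov class determines the framing.
\item A framing extends over the trace of a surgery along a loop of Maslov index zero.
\end{itemize}
The \emph{standard framing} of a sphere comes from its round embedding. Its Maslov class vanishes.

An isotopy through totally real embeddings between two Lagrangian embeddings gives a formal isotopy. Indeed, polar decomposition deforms the isomorphisms $df_t\otimes\C$ to ones which are unitary for the induced metrics, and it does nothing where $f_t$ is Lagrangian.

\begin{proposition}\label{prop:finite}
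Let $L$ be a closed, connected, non-orientable manifold of dimension $n\geq3$. The Lagrangian embeddings $L\to\C^n$ with a given framing fall into finitely many formal isotopy classes.
\end{proposition}

\begin{proof}
Fix one such embedding $f_0$, and let $\overline{\Emb}$ be the homotopy fibre over $f_0$ of the map $\Emb(L,\R^{2n})\to\Imm(L,\R^{2n})$. Any other one is joined to $f_0$ by a path of Lagrangian immersions, and so defines a point of $\overline{\Emb}$. If two such points lie in the same path component, then the two embeddings are joined by a smooth isotopy which, as a path of immersions, is homotopic with fixed endpoints to a path of Lagrangian immersions. Taking differentials gives a formal isotopy. It therefore suffices to show that $\pi_0\overline{\Emb}$ is finite.

We use the tower $T_3\to T_2\to T_1\simeq\Imm(L,\R^{2n})$ of embedding calculus, through the following two results. Write $C_k$ for ordered configuration spaces and $\mathfrak S_k$ for the symmetric group.
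\begin{enumerate}
\item The map $\Emb(L,\R^{2n})\to T_k$ is $(k(n-2)-n+1)$-connected \cite[Corollary~2.5]{GW}, \cite{GK}.
\item The homotopy fibre of $T_k\to T_{k-1}$ over an embedding $f$ is the space of compactly supported sections of a fibration with a preferred section over $C_k(L)/\mathfrak S_k$. The fibre $G_k$ over a configuration $S$ is the total homotopy fibre of the cube $R\mapsto\Emb(R,\R^{2n})$, for $R\subset S$, based at $f|_S$ \cite[Section~9]{Wei}.
\end{enumerate}
By (1), the map to $T_3$ is $1$-connected, so $\overline{\Emb}$ has the same path components as the homotopy fibre of $T_3\to T_1$. Hence it is enough to show that the section spaces in (2) have finitely many components for $k=2,3$.

Here $G_2\simeq S^{2n-1}$, and $G_3$ is the homotopy fibre of $S^{2n-1}\vee S^{2n-1}\to S^{2n-1}\times S^{2n-1}$, which is $(4n-4)$-connected. By obstruction theory, we have to check that the finitely generated groups $H^i_c(C_k(L)/\mathfrak S_k;\pi_iG_k)$ are finite. The coefficient system becomes constant on $C_k(L)$, where it is pulled back from the simply connected space $C_k(\R^{2n})$. By transfer, it suffices that
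\[
H^i_c(C_2(L);\Q)=0\ \text{ for } i\geq 2n-1,\qquad H^i_c(C_3(L);\Q)=0\ \text{ for } i\geq 4n-3 .
\]
The first group is $H^i(L\times L,\Delta;\Q)$, where $\Delta$ is the diagonal. It vanishes by the K\"unneth formula and the exact sequence of the pair, since $H^j(L;\Q)=0$ for $j\geq n$. The second vanishes because $4n-3\geq 3n$ and $C_3(L)$ is a connected non-orientable manifold of dimension $3n$.
\end{proof}

\subsection{Discs of minimal area}\label{ssec:discs}

Let $(X,\omega)$ be geometrically bounded with $\omega|_{\pi_2(X)}=0$. We use the monotonicity lemma \cite{Sik} in the following form. A non-constant $J$-holomorphic disc with boundary on a Lagrangian $L$ has area at least $Cr^2$ in every ball of radius $r\leq r_0$ centred on its image. The constants $C,r_0>0$ depend only on the local geometry of $J$ and $L$.

Call a closed connected Lagrangian $L\subset X$ \emph{admissible} if $b_1(L)=1$ and the map $\pi_1(L)\to\pi_1(X)$ is trivial. Admissibility is preserved by Lagrangian isotopies. The area of a disc with boundary on $L$ then depends only on the boundary loop. It is given by $a\cdot\deg$, where $\deg\colon\pi_1(L)\to\Z$ is onto and $a\geq0$. Suppose that $a>0$; we call it the \emph{minimal area} of $L$.

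For a conjugacy class $c$ in $\pi_1(L)$ of degree one, let $\cM(c,J)$ be the space of $J$-holomorphic discs with boundary in the class $c$ and one boundary marked point, modulo reparametrization. Call $J$ \emph{regular} if the linearized Cauchy--Riemann operator is onto at every disc of area $a$.

Every non-constant disc has area at least $a$, and there are no non-constant holomorphic spheres. Hence discs of area $a$ do not bubble. They are also simple: by Lazzarini's theorem \cite{Laz}, a disc decomposes into covers of simple discs whose areas, counted with multiplicity, add up to its own. The monotonicity lemma confines them to a compact set. By transversality for simple curves \cite{MS} and Gromov compactness \cite{Fra}, a generic $J$ is regular, and for regular $J$ the space $\cM(c,J)$ is a closed manifold. Its components of Maslov index $\mu$ have dimension $\dim L+\mu-2$. Using evaluation at the marked point, we define
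\[
\nu(L,c)=\operatorname{ev}_*[\cM(c,J)]\in H_*(L;\Z_2),\qquad \cS(L)=\{c \mid \nu(L,c)\neq0\}.
\]
We call $\cS(L)$ the \emph{support} of $L$.

\begin{proposition}\label{prop:invariance}
The support does not depend on the regular $J$. If $L_0$ is admissible with non-empty support, then any Lagrangian isotopy from $L_0$ to $L_1$ takes $\cS(L_0)$ to $\cS(L_1)$.
\end{proposition}

\begin{proof}
Transport $\deg$ along the isotopy $L_t$. The area class of $L_t$ is $a(t)\deg$ for a continuous function $a$. Suppose first that $a(t)>0$ for all $t$, and join regular structures for $L_0$ and $L_1$ by a generic path $J_t$. The arguments above apply for each $t$, so the discs of area $a(t)$ on $L_t$ are simple and do not bubble. The parametrized moduli space is therefore a compact cobordism, and the classes $\nu$ agree. The constant isotopy gives independence of $J$.

It remains to exclude a first zero $t_*$ of $a$. Fix any $J$. For $t<t_*$ the support of $L_t$ is non-empty, so $L_t$ bounds a $J$-holomorphic disc of area $a(t)$; otherwise $J$ would be regular with empty moduli spaces. As $t\to t_*$, this contradicts the monotonicity lemma for the compact family $L_t$.
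\end{proof}

All our computations of supports use the following lemma.

\begin{lemma}\label{lem:local}
Let $B\subset\C^n$ be a closed isotropic submanifold with neighbourhoods $U'\Subset U$. Let $\varpi\colon U\to T^*B$ be a submersion which is holomorphic for almost complex structures $J$ on $\C^n$ and $J_B$ on $T^*B$. For small $a>0$, let $L_a\subset\C^n$ be admissible Lagrangians of minimal area $a$ such that
\begin{enumerate}
\item $\varpi$ restricts to a submersion from $L_a\cap U$ to the zero section;
\item outside $U'$, the $L_a$ are empty or converge smoothly to a Lagrangian submanifold as $a\to0$.
\end{enumerate}
Then, for small $a$, every $J$-holomorphic disc of area $a$ with boundary on $L_a$ lies in a fibre of $\varpi$. It is regular if it is regular as a disc in that fibre.
\end{lemma}

\begin{proof}
By (2) and the monotonicity lemma, the area of a non-constant disc which leaves $U$ is bounded below independently of $a$. So for small $a$, a disc $u$ of area $a$ lies in $U$. The disc $\varpi\circ u$ has boundary on the zero section, so it has area zero and is constant. The linearized operator at $u$ preserves the subbundle tangent to the fibre. On the quotient it induces the standard operator on the trivial bundle pair $(\C^{\dim B},\R^{\dim B})$, which is onto.
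\end{proof}

\section{Construction}\label{sec:construction}

Sections~\ref{ssec:mobius}--\ref{ssec:caps} construct the Lagrangians of Theorem~\ref{thm:A}. Sections~\ref{ssec:tubes} and~\ref{ssec:clifford}, which are independent of them, construct those of Theorem~\ref{thm:B}.

\subsection{A M\"obius band and its cone}\label{ssec:mobius}

For $a\geq0$, set
\[
F_a=\bigl\{(xe^{2i\theta},\,ye^{-i\theta})\ \big|\ x\geq0,\ \ y,\theta\in\R,\ \ 2x^2-y^2=2a/\pi\bigr\}\subset\C^2 .
\]
The form $\lambda_0$ restricts to $(a/\pi)\,d\theta$, so $F_a$ is Lagrangian. For $a>0$, the coordinates $(\theta,y)\sim(\theta+\pi,-y)$ identify $F_a$ with an open M\"obius band. Along its core $\gamma=\{y=0\}$, the tangent spaces are $ie^{2i\theta}\R\oplus e^{-i\theta}\R$ with $\theta\in[0,\pi]$. Thus $\gamma$ has area $a$ and Maslov index $2-1=1$. As $a\to0$, the band converges smoothly away from the origin to $F_0$, which is the cone over the Legendrian knot
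\[
\Lambda(\theta)=\tfrac1{\sqrt3}\bigl(e^{2i\theta},\sqrt2\,e^{-i\theta}\bigr)\in S^3,\qquad\theta\in\R/2\pi\Z .
\]

\begin{lemma}\label{lem:mobiusdisc}
For $a>0$, the only holomorphic disc of area $a$ with boundary on $F_a$ is $\zeta\mapsto(\sqrt{a/\pi}\,\zeta,0)$, up to reparametrization. It is regular.
\end{lemma}

\begin{proof}
Let $u=(u_1,u_2)$ be such a disc. Along its boundary $\theta$ increases by $\pi$, so $u_1$ winds once around the origin and has exactly one zero. The holomorphic function $u_1u_2^2$ is real on the boundary, so it is constant, and the constant is zero. Hence $u_2\equiv0$, the boundary lies on $\gamma$, and $u_1$ is a biholomorphism onto the disc of area $a$. The linearized problem splits into line bundles of Maslov indices $2$ and $-1$. Both indices are at least $-1$, so both operators are onto.
\end{proof}

Let $B=S^1\times S^{n-3}\subset\R^2\times\R^{n-2}=\R^n$. The two radial coordinates give a tubular neighbourhood of $B$ in $\R^n$. Its cotangent lift identifies a neighbourhood of $B$ in $\C^n$ with a neighbourhood of $\{0\}\times B$ in $\C^2\times T^*B$. For small $r$, we write $U_r=\{|z|<r,\ |p|<r\}$, where $z\in\C^2$ and $p$ is the covector in $T^*B$.

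Both $\lambda_0+\lambda_{\can}$ and the standard primitive on $\C^n$ vanish on $B$, so their difference is exact near $B$. We can therefore choose a primitive $\lambda$ of $\omega$ on $\C^n$ which equals $\lambda_0+\lambda_{\can}$ near $B$. Then $(\C^n\setminus B,\lambda)$ is a simply connected Liouville manifold with a negative end at $B$. In this end, $(F_0\setminus\{0\})\times B$ is a cylinder over a connected Legendrian $\Lambda\times B$.

\begin{lemma}\label{lem:loose}
The Legendrian $\Lambda\times B$ is loose.
\end{lemma}

\begin{proof}
The torus knot $\Lambda$ has type $(2,-1)$, so it is an unknot. Its rotation number is $\pm1$, since $\det(\Lambda,\Lambda')$ is a constant multiple of $e^{i\theta}$. By the classification of Legendrian unknots \cite{EF}, it is a stabilization. So there is a standard contact box $Z\subset S^3$ in which $\Lambda$ is a zigzag.

The contact manifold at the negative end is the space of Liouville trajectories in $(\C^2\times T^*B)\setminus B$. Its open subset $\{z\neq0\}$ is $S^3\times T^*B$, with contact form $\lambda_0+\lambda_{\can}$. Changing the contact form on $Z$ amounts to rescaling the cotangent fibres, so we may use the standard form on $Z$. The cotangent bundle of a coordinate ball in $B$ contains $\{|q|<\rho,\ |p|<\rho\}\subset T^*\R^{n-2}$ for every $\rho$, compatibly with Liouville forms and zero sections. For large $\rho$, the product of this set with $Z$ is a loose chart in the sense of Murphy \cite{Mur}.
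\end{proof}

\subsection{The manifold $L$}\label{ssec:manifold}

Let $\Mb$ be a compact M\"obius band with coordinates $(\theta,y)$ and core $\gamma$, as above. Let $M_3$ be the exterior of the right-handed trefoil, and let $m,\ell\in\Pi=\pi_1(M_3)$ be the meridian and the longitude.

\begin{lemma}\label{lem:manifold}
For every $n\geq3$, there is a closed $n$-manifold $L=(\Mb\times B)\cup M$ with a framing $\Phi$ such that the following holds.
\begin{enumerate}
\item The piece $M$ is connected, and it is non-orientable if $n\geq4$.
\item The first factor of $B$ represents $\ell$, and
\[
\pi_1(L)=\begin{cases}
\langle\,\Pi,\gamma\mid \gamma^2=m,\ [\gamma,\ell]=1\,\rangle, & n=3,\\
\langle\,\Pi,\gamma,\tau\mid \gamma^2=\tau^2=m,\ [\gamma,\ell]=[\tau,\ell]=1\,\rangle, & n\geq4.
\end{cases}
\]
Thus $b_1(L)=1$. The Maslov class of $\Phi$ is the generator $\deg$ of $H^1(L;\Z)$ with $\deg\gamma=1$ and $\deg\ell=0$.
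\item On $\Mb\times B$, the framing $\Phi$ is the product of a framing of $\Mb\times S^1$ and the standard framing of $S^{n-3}$.
\item Every Lagrangian immersion $L\to\C^n$ with framing $\Phi$ and transverse double points has an even number of them.
\end{enumerate}
\end{lemma}

\begin{proof}
Form $L_3=(\Mb\times S^1)\cup M_3$ by gluing $\partial\Mb$ to $m$ and $S^1$ to $\ell$. Then $H_1(L_3)=\Z\gamma$, and $w_1(L_3)$ is the reduction of $\deg$. The class $c_1(TL_3\otimes\C)$ is the Bockstein of $w_1$, so it vanishes. Hence $L_3$ has a framing with Maslov class $\deg$. This gives (1)--(3) for $n=3$.

For $n\geq4$, start from $L_3\times S^{n-3}$ with the product framing, and modify it away from $\Mb\times B$. First take the connected sum with the non-orientable $S^{n-1}$-bundle over the circle, framed so that its generating loop $\tau$ has Maslov index one. Then perform surgery along loops representing $\tau^2m^{-1}$, $[\tau,\ell]$ and, if $n=4$, the factor $S^{n-3}$. These loops have Maslov index zero. So their normal bundles are trivial and the framing extends over the trace. This gives (1)--(3).

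For (4), recall that the parity of the number of double points is invariant under regular homotopy. It thus depends only on $\Phi$. Suppose that it is odd. We use a simply connected closed $n$-manifold $N$ with a Lagrangian immersion into $\C^n$ having an even number of double points.
\begin{itemize}
\item For $n=3$, take $N=S^3$ with the framing of a totally real embedding \cite{AR}. A Lagrangian immersion with this framing is regularly homotopic to that embedding.
\item For $n\geq4$, take $N=S^2\times S^{n-2}$. Over $S^2\times D^{n-2}\subset\R^n$, consider the function $\phi(q,v)=(2+q_1)(1-|v|^2)$. The graphs of $\pm d(\phi^{3/2})$ form an immersed copy of $N$. Its two double points correspond to the critical points of $\phi$.
\end{itemize}
Place $N$ so that it meets an immersed copy of $L$ transversely, with at least one intersection point in $M$. The number of intersection points is even. Lagrangian surgery \cite{Pol2} at one such point of $M$ gives a Lagrangian immersion of $L\#N$ with an even number of double points. Replacing $(L,\Phi)$ by $L\#N$ with the framing of this immersion achieves (4) and preserves (1)--(3).
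\end{proof}

\subsection{Capping off}\label{ssec:caps}

We need the following case of the $h$-principle for Lagrangian caps.

\begin{theorem}[{Eliashberg--Murphy \cite[Theorem~2.3]{EMu}}]\label{thm:EM}
Let $Y$ be a simply connected Liouville manifold of dimension $2n\geq6$ with a negative end. Let $g\colon N\to Y$ be a proper exact Lagrangian immersion of a connected manifold, which is cylindrical over a connected loose Legendrian in the negative end. Assume that $g$ has a finite, even number of double points, all transverse, and that $n$ is odd or $N$ is non-orientable. If $n=3$, assume also that $Y\setminus g(N)$ contains arbitrarily large symplectic balls. Then $g$ is connected to an embedding by a compactly supported Lagrangian regular homotopy.
\end{theorem}

\begin{proposition}\label{prop:caps}
For every $k\geq1$, there is a monotone Lagrangian embedding $f_k\colon L\to\C^n$ with framing $\Phi$ whose support consists of the conjugacy class of $\gamma\ell^k$ alone.
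\end{proposition}

\begin{proof}
Reparametrize $\Mb\times B\subset L$ by the shear
\[
j_k(\theta,y;s,q)=(\theta,y;\,s+k\theta/\pi,\,q),\qquad (s,q)\in S^1\times S^{n-3}.
\]
It takes the core $\gamma\times\{\mathrm{pt}\}$ to a loop in the class $\gamma\ell^k$, and it preserves $\deg$.

Let $L^\circ=L\setminus(\gamma\times B)$, which is diffeomorphic to the interior of $M$. The map $j_k$ and the coordinates $(\theta,y)$ identify the end of $L^\circ$ with the end of $(F_0\setminus\{0\})\times B$ at $B$. By a \emph{cap} we mean a Lagrangian immersion $g\colon L^\circ\to\C^n\setminus B$ with transverse double points which is given by this identification outside a compact set.

\smallskip
\emph{Step 1: Smoothing a cap.} Given a cap $g$, choose $r$ so that its image meets $U_{3r}$ only in the conical end. Consider the collar of the cone where $r<|z|<2r$. Over this collar and for small $a$, the Lagrangian $F_a\times B$ is the graph of a closed one-form $\eta_a$ in a Weinstein neighbourhood of $g$. We have $\eta_a\to0$ in $C^\infty$, and comparing the periods of $\lambda$ gives $[\eta_a]=a\deg$.

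Fix a closed one-form $\beta$ on $L$ representing $\deg$. Then $\eta_a=a\beta+dh_a$ on the collar, with $h_a\to0$. Cutting off $h_a$ extends $\eta_a$ to a small closed form on the part of $L^\circ$ beyond the collar. Its graph, together with $F_a\times B$, defines a Lagrangian immersion $g_a\colon L\to\C^n$. For small $a$, it has as many double points as $g$, and its image meets $U_r$ in $F_a\times B$. Outside $U_{r/2}$ it converges smoothly to $g$ as $a\to0$.

\smallskip
\emph{Step 2: An immersed cap.} Compare $j_k^*\Phi$ with the framing of $F_a\times B\subset\C^n$. Each is the product of a framing of $\Mb\times S^1$ and the standard framing of $S^{n-3}$. In both cases the Maslov class is $1$ on $\gamma$ and $0$ on $S^1$. Since $\Mb\times S^1$ is homotopy equivalent to a torus, the two framings agree.

We can thus represent $\Phi$ by a trivialization which is that of the model on $\Mb\times B$. The form $\lambda$ vanishes on the cone. So the relative Gromov--Lees theorem extends the cone to a Lagrangian immersion $g\colon L^\circ\to\C^n$ realizing this trivialization. As $n+\dim B<2n$, a generic compactly supported Lagrangian perturbation makes $g$ a cap. By construction, its smoothings have framing $\Phi$. By Step~1 and Lemma~\ref{lem:manifold}(4), the cap has an even number of double points.

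The cap is exact. Indeed, $g^*\lambda$ extends by zero to a closed form on $L$. This form vanishes along $\gamma$, and $\gamma$ generates $H_1(L;\R)$.

\smallskip
\emph{Step 3: An embedded cap.} The image of $g$ is bounded in $\C^n$, so its complement contains arbitrarily large balls. By Lemmas~\ref{lem:loose} and~\ref{lem:manifold}(1), Theorem~\ref{thm:EM} applies with $Y=\C^n\setminus B$. It gives an embedded cap, which we again call $g$. The regular homotopy is compactly supported, so the smoothings $g_a$ still have framing $\Phi$. They are now embeddings. Their area class is $a\deg$, as one sees on the core, and their Maslov class is $\deg$. Hence they are monotone and admissible, with minimal area $a$.

\smallskip
\emph{Step 4: The support.} Choose $J$ equal to $i\oplus J_B$ on $U_r$, and apply Lemma~\ref{lem:local} to the projection $U_r\to T^*B$. Together with Lemma~\ref{lem:mobiusdisc}, it shows that for small $a$ there is exactly one disc of area $a$ over each point of $B$, that there are no others, and that all are regular. Their boundaries lie in the class $c$ of $\gamma\ell^k$. The evaluation map is a diffeomorphism from $\cM(c,J)$ onto the hypersurface $\gamma\times B\subset L$. This hypersurface is non-zero in $H_{n-1}(L;\Z_2)$, because a push-off of $\gamma$ in $\Mb$ meets it transversely in one point. So $f_k=g_a$ has support $\{c\}$.
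\end{proof}

\subsection{Tubes}\label{ssec:tubes}

The second construction uses the following standard consequence of Gromov's $h$-principle.

\begin{lemma}\label{lem:isotropic}
Let $B$ be a closed isotropic submanifold of a symplectic $2n$-manifold $W$, with $\dim B<n$. Every homotopy class of symplectic trivializations of $TW|_B$ is induced by a symplectic embedding of a neighbourhood of $B$ into $\C^n$. After shrinking the neighbourhood, this embedding is unique up to isotopy through symplectic embeddings.
\end{lemma}

\begin{proof}
Since $2\dim B+2\leq2n$, the space $\Emb(B,\R^{2n})$ is non-empty and connected, and the space of monomorphisms $TB\to\R^{2n}$ is simply connected. So a trivialization, or a path of trivializations, provides the formal data for the $h$-principle for subcritical isotropic embeddings \cite[Section~12.4]{EMi}. This gives an isotropic embedding of $B$, or an isotopy of such embeddings, together with trivializations of the symplectic normal bundle. Weinstein's isotropic neighbourhood theorem, with parameters, extends them to a neighbourhood.
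\end{proof}

Let $P$ be a closed connected $(n-1)$-manifold. A \emph{tube} is an embedding $P\times D\to\C^n$, where $D\subset\C$ is a closed disc, under which $\omega$ pulls back to a positive area form on $D$. Its boundary $P\times\partial D$ is Lagrangian. So is $P\times I$ for any arc $I\subset D$, and this gives a framing of $P$. We write $x\in\pi_1(P\times\partial D)$ for the class of $\partial D$.

\begin{lemma}\label{lem:tubes}
Every framing $\Phi$ of $P$ comes from a tube, and the boundaries of any two such tubes are Lagrangian isotopic. If $b_1(P)=0$, then such a boundary $\Theta(P,\Phi)$ is monotone, has minimal Maslov number two, and has support $\{x\}$.
\end{lemma}

\begin{proof}
A framing of $P$ is the same as a homotopy class of symplectic trivializations of the tangent bundle of $T^*P\times\C$ along $P\times\{0\}$. Lemma~\ref{lem:isotropic} thus gives a tube. Conversely, the coisotropic neighbourhood theorem \cite{Got} extends any tube, near $P\times\{\mathrm{pt}\}$, to a symplectic embedding of a neighbourhood of $P\times\{0\}$ in $T^*P\times\C$. Shrinking $\partial D$ is a Lagrangian isotopy, so uniqueness follows from Lemma~\ref{lem:isotropic} as well.

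If $b_1(P)=0$, then the area and Maslov classes are determined by their values on $x$, which are positive and $2$, respectively. For a thin tube, Lemma~\ref{lem:local} applies to $T^*P\times\C\to T^*P$. The discs of minimal area are the regular discs $\{p\}\times D$, and the evaluation map is a diffeomorphism. So the support is $\{x\}$. By Proposition~\ref{prop:invariance}, this holds for every tube.
\end{proof}

\subsection{Bundles of Clifford tori}\label{ssec:clifford}

Suppose now that $S^1$ acts freely on $P$. Let $h\in\pi_1(P)$ be the class of an orbit, which is central. Let $V=(P\times D^2)/S^1$ be the associated disc bundle, where $S^1$ acts diagonally and rotates $D^2$ with weight one. We identify $P$ with $\partial V$ by $p\mapsto[p,1]$.

\begin{proposition}\label{prop:clifford}
Assume that $b_1(P)=0$ and that the framing $\Phi$ of $P$ extends over $V$. Then there is a monotone Lagrangian $K\cong S^1\times P$ in $\C^n$ which is formally isotopic to $\Theta(P,\Phi)$. If $x$ denotes the class of the first factor, then
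\[
\cS(K)=\begin{cases}\{x,\,xh\}, & h\neq1,\\ \emptyset, & h=1.\end{cases}
\]
\end{proposition}

\begin{proof}
\emph{Step 1: The model.} Put $B=P/S^1$. Choose a connection form $A$ on $P$, with curvature $R\in\Omega^2(B)$, and let $\widehat P\to T^*B$ be the pull-back of $P$. Let $S^1$ act on $\C^2$ with weights $(1,-1)$. The value of $\lambda_0$ on the generator of this action is the moment map $H=\pi|z_1|^2-\pi|z_2|^2$. The invariant form $\lambda_{\can}+\lambda_0-HA$ vanishes on the diagonal orbits in $\widehat P\times\C^2$. So it descends to
\[
W=(\widehat P\times\C^2)/S^1 .
\]
Let $\Omega$ be its differential. The horizontal and vertical subspaces of the bundle $W\to T^*B$ are $\Omega$-orthogonal. On them, $\Omega$ equals $\omega_{\can}-HR$ and the standard form of $\C^2$, respectively. Hence $\Omega$ is symplectic.

The submanifold $(P\times\{(\zeta,\bar\zeta)\mid\zeta\in\C\})/S^1$ is Lagrangian. It is a copy of the interior of $V$ and contains $B$ as its zero section. An extension of $\Phi$ over $V$ therefore trivializes $TW|_B$. By Lemma~\ref{lem:isotropic}, we may regard a neighbourhood $U$ of $B$ in $W$ as a subset of $\C^n$, in such a way that the Lagrangian $V\cap U$ has the chosen framing.

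\smallskip
\emph{Step 2: The Lagrangians.} The map $(H,z_1z_2)\colon\C^2\to\R\times\C$ is a principal circle bundle away from the origin. Let $\Gamma\subset\C$ be a circle and let $\varepsilon\in\R$, with $\varepsilon\neq0$ or $0\notin\Gamma$. The preimage $T(\varepsilon,\Gamma)$ of $\{\varepsilon\}\times\Gamma$ is an invariant Lagrangian torus in $\C^2$. Set
\[
K(\varepsilon,\Gamma)=(P\times T(\varepsilon,\Gamma))/S^1\subset W .
\]
Its tangent space is the sum of the horizontal lift of $TB$ and the tangent space of the torus. Hence
\begin{equation}\label{eq:curvature}
\Omega|_{K(\varepsilon,\Gamma)}=-\varepsilon R .
\end{equation}
For $t\in[0,1]$, let $\Gamma_t$ be the circle of radius $a/\pi$ centred at $2at/\pi$. We take $a$ and $\varepsilon$ small enough that all the submanifolds below lie in $U$.

Define $K=K(0,\Gamma_0)$. It is Lagrangian by \eqref{eq:curvature}, and it is a bundle of Clifford tori $\{|z_1|=|z_2|=\rho\}$ with $\pi\rho^2=a$. We parametrize it by
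\[
S^1\times P\to K,\qquad (s,p)\mapsto[p,\rho e^{2\pi is},\rho].
\]
The loop $x$ has area $a$ and Maslov index $2$. Since $b_1(P)=0$, the Lagrangian $K$ is monotone and admissible, with minimal area $a$.

The circle $\Gamma_1$ bounds a disc $D$ in the right half-plane. The Lagrangian $K(0,\Gamma_1)$ is the boundary of the tube
\[
P\times D\to U,\qquad (p,w)\mapsto[p,\sqrt w,\sqrt w].
\]
Over the arc $D\cap\R$, this tube lies in $V$. So its framing is $\Phi$, and $K(0,\Gamma_1)=\Theta(P,\Phi)$.

\smallskip
\emph{Step 3: The formal isotopy.} Starting from $K(0,\Gamma_0)$, raise the level from $0$ to $\varepsilon$, move $\Gamma_0$ to $\Gamma_1$ through the circles $\Gamma_t$, and lower the level back to $0$. This is a smooth isotopy, contained in a compact set which does not depend on small $\varepsilon>0$. By \eqref{eq:curvature}, its tangent vectors satisfy
\[
|\omega(v,v')|\leq C\varepsilon\,|v|\,|v'|
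\]
in the Euclidean metric of $\C^n$, with $C$ independent of $\varepsilon$. When $C\varepsilon<1$, no tangent space contains a complex line. The isotopy is then totally real, and so it gives a formal isotopy.

\smallskip
\emph{Step 4: The support.} On $W$, take the almost complex structure which is the horizontal lift of some $J_B$ and is equal to $i$ on the fibres. It is tame near $B$, and the projection to $T^*B$ is holomorphic. Shrink $U$, extend the structure to $\C^n$, and apply Lemma~\ref{lem:local}.

A holomorphic disc of area $a$ on the Clifford torus has one component of degree one and one constant component. It is regular, since its linearized problem splits with Maslov indices $2$ and $0$. So the moduli space has two components, one for each coordinate, and evaluation maps each of them diffeomorphically onto $K$. Discs in the first coordinate have boundary class $x$. Those in the second have boundary class $xh$, because
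\[
[p,\rho,\rho e^{2\pi it}]=[t\cdot p,\rho e^{2\pi it},\rho].
\]
If $h\neq1$, these are distinct central elements, and both lie in the support. If $h=1$, the two components cancel modulo two.
\end{proof}

\section{Comparison}\label{sec:comparison}

\subsection{Proof of Theorem~\ref{thm:A}}

Rescale the embeddings $f_k$ of Proposition~\ref{prop:caps} so that their area class is $\deg$. They all have framing $\Phi$, and $L$ is non-orientable. By Proposition~\ref{prop:finite}, infinitely many of them lie in one formal isotopy class. It remains to show that a Lagrangian isotopy from $f_k(L)$ to $f_l(L)$ forces $k=l$.

By Proposition~\ref{prop:invariance}, such an isotopy gives an automorphism of $\pi_1(L)$ taking the conjugacy class of $\gamma\ell^k$ to that of $\gamma\ell^l$. So the groups
\[
Q_k=\pi_1(L)/\langle\!\langle\gamma\ell^k\rangle\!\rangle
\]
satisfy $Q_k\cong Q_l$. We show that $Q_k$ determines $k$.

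For $n=3$, eliminating $\gamma=\ell^{-k}$ from the presentation in Lemma~\ref{lem:manifold} shows that $Q_k$ is
\[
\Pi_k=\Pi/\langle\!\langle m\ell^{2k}\rangle\!\rangle ,
\]
the fundamental group of the $\frac1{2k}$-surgery on the trefoil. By \cite{Mos}, this manifold is the Brieskorn sphere $\Sigma(2,3,12k-1)$. It is Seifert fibred over a hyperbolic orbifold. Hence $\Pi_k$ is torsion-free, and its quotient by the centre is the triangle group of type $(2,3,12k-1)$. The largest order of a torsion element in that group is $12k-1$. So $\Pi_k$ determines $k$.

For $n\geq4$, substituting $\sigma=\tau\ell^k$ gives
\[
Q_k=\langle\,\Pi_k,\sigma\mid\sigma^2=1,\ [\sigma,\ell]=1\,\rangle .
\]
Sending $\sigma$ to $1$ defines a surjection onto the torsion-free group $\Pi_k$, whose kernel is generated by the conjugates of $\sigma$. This kernel is therefore the subgroup generated by all torsion elements of $Q_k$. So $Q_k$ determines $\Pi_k$, and hence $k$. \qed

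\subsection{Proof of Theorem~\ref{thm:B}}

A formal isotopy preserves the Maslov class. The Lagrangians of Lemma~\ref{lem:tubes} and Proposition~\ref{prop:clifford} are monotone, so after rescaling it also preserves their area classes.

For the first two items, let $P=S^3$ if $n=4$, and $P=S^3\times S^{n-4}$ if $n\geq6$, with the Hopf action on $S^3$. The tangent bundle of $V$ is stably pulled back from $S^2$, and the complexification of any real bundle over $S^2$ is trivial. So $V$ has a framing; let $\Phi$ be its restriction to $P$. As $P$ is simply connected, $h=1$. The Lagrangians $\Theta(P,\Phi)$ and $K$ are formally isotopic, and their supports are $\{x\}$ and $\emptyset$. By Proposition~\ref{prop:invariance}, they are not Lagrangian isotopic.

Now let $n\geq7$. We construct one framed manifold $P$ with infinitely many suitable circle actions. The group $G=\pi_1(\Sigma(2,3,7))$ is perfect, and its centre is an infinite cyclic group $\langle h\rangle$. Let $\overline G=G/\langle h\rangle$. Embed the wedge of $S^2$ and a finite presentation complex of $\overline G$ into $\R^{n-2}$, and let $B'$ be the boundary of a regular neighbourhood. It is a stably parallelizable manifold of dimension $n-3$. Since $n-2\geq5$, general position shows that the retraction of $B'$ to the complex is an isomorphism on $\pi_1$ and onto on $\pi_2$.

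Let $P\to B'$ be the principal $T^2$-bundle whose first Euler class is pulled back from a generator of $H^2(S^2;\Z)$, and whose second is the pull-back of the class in $H^2(\overline G;\Z)$ of the central extension $G$. The second circle bundle has fundamental group $G$, with fibre class $h$. The first Euler class takes the value $1$ on a sphere, which lifts to the second bundle. So the first circle fibre is contractible in $P$. Thus $\pi_1(P)=G$ and $b_1(P)=0$. For $j\geq1$, the subgroup $\{(t,jt)\}\subset T^2$ acts freely on $P$ with orbit class $h^j$. Let $V_j$ be the associated disc bundle.

We claim that a single framing of $P$ extends over every $V_j$. Let $\partial_1,\partial_2$ generate the $T^2$-action, and choose a connection. Let $E=(P\times\C)/T^2$, where $T^2$ acts on $\C$ through its first factor. This bundle over $B'$ is pulled back from $S^2$. We may therefore fix a stable trivialization of the complexification of the real bundle
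\[
TB'\oplus\R\oplus E .
\]
The bundle $TV_j$ is the sum of the horizontal distribution, the line spanned by $\partial_2$, and the tangent spaces of the discs. This identifies it with the pull-back of $TB'\oplus\R\oplus E$, and gives $V_j$ a framing.

To restrict this framing to $P=\partial V_j$, let $e(p)=[p,1]$ be the tautological section of $E$ over $P$. On horizontal vectors, the identification is the projection to $TB'$. It sends the outward normal to $(0,0,e)$, and
\[
\partial_2\mapsto(0,1,0),\qquad \partial_1\mapsto(0,-j,-2\pi i\,e).
\]
The last formula holds because $\partial_1+j\partial_2$ is identified in $V_j$ with minus the rotation of the disc. Only this formula involves $j$, and replacing $j$ by $tj$, for $t\in[0,1]$, is a homotopy through isomorphisms. So the restriction $\Phi$ is independent of $j$, as claimed.

Proposition~\ref{prop:clifford} now gives Lagrangians $K_j\cong S^1\times P$, all formally isotopic to $\Theta(P,\Phi)$, with $\cS(K_j)=\{x,xh^j\}$. The support generates a subgroup of index $j$ in the centre $\langle x,h\rangle\cong\Z^2$ of $\pi_1(K_j)$. By Proposition~\ref{prop:invariance}, this index is invariant under Lagrangian isotopy. \qed

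\subsection{Proof of Corollary~\ref{cor:C}}

Identify the Darboux ball with a ball in $\C^n$ centred at the origin, and fix a smaller closed concentric ball of radius $\rho$. Let $L'\subset\C^n$ be one of the Lagrangians of Theorem~\ref{thm:A}, and let $J$ be a regular structure for it which is standard outside a compact set.

Rescale $L'$ and $J$ by a small factor $\delta$, so that $\delta L'$ lies in the ball of radius $\rho/2$ and the rescaled structure is standard outside that ball. Extend the structure from the ball of radius $\rho$ to $X$. In $X$ as well as in $\C^n$, a disc with boundary on $\delta L'$ which leaves the ball of radius $\rho$ has to cross a fixed standard shell. Its area is then bounded below independently of $\delta$. So for small $\delta$, the discs of minimal area are the same in $X$ and in $\C^n$. Hence $\delta L'$ is admissible in $X$ and has the same support as $L'$.

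Do this for each of the infinitely many Lagrangians, with $\delta$ depending on the Lagrangian. By Proposition~\ref{prop:invariance} and the proof of Theorem~\ref{thm:A}, the results are pairwise not Lagrangian isotopic in $X$. Any formal isotopy between two of them can be rescaled into the ball, and rescaling is itself a Lagrangian isotopy. So they are formally isotopic in the ball. \qed

\begin{remark}
The knots are untied by taking the product with a circle. Indeed, $L'\times S^1\subset\C^{n+1}$ bounds the tube $L'\times D$, whose framing is that of $L'$. By Lemma~\ref{lem:tubes}, formally isotopic Lagrangians have Lagrangian isotopic products with a circle. So Theorem~\ref{thm:A} in higher dimensions does not follow from the case $n=3$ by multiplying with circles.
\end{remark}

Our invariant needs $b_1=1$ and $\omega|_{\pi_2(X)}=0$, and it leaves the following open.

\begin{question}
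Are there formally isotopic Lagrangian tori in $\C^n$ which are not Lagrangian isotopic? Does Theorem~\ref{thm:B} have an analogue for $n=3$ or $n=5$? Do the knots constructed here survive in the compactifications $Q^n$ and $\C P^n$ considered in \cite{BP}?
\end{question}

\end{document}
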